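# Anomalous partially hyperbolic diffeomorphisms: dynamical coherence and conservative realization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bonatti, Gogolev and Potrie constructed stably ergodic, robustly transitive partially hyperbolic diffeomorphisms with no iterate homotopic to the identity, on 3-manifolds that carry Anosov flows. We prove that such diffeomorphisms can also be robustly dynamically coherent and plaque expansive. Thus Pujals' conjecture fails even for systems that are both transitive and dynamically coherent. We determine exactly which mapping classes of a surface are induced by coherent examples on its unit tangent bundle. We also show that every self orbit equivalence of a transitive Anosov flow on a closed 3-manifold is homotopic to a volume preserving, stably ergodic, robustly transitive partially hyperbolic diffeomorphism.

## 1. Introduction

Manifolds are closed and connected. Flows and volumes are $C^\infty$.

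A diffeomorphism $f$ of a 3-manifold is *partially hyperbolic* if it has an invariant dominated splitting into line bundles $E^s_f\oplus E^c_f\oplus E^u_f$, with $E^s_f$ uniformly contracted and $E^u_f$ uniformly expanded. It is *absolutely* partially hyperbolic if, for some iterate, the three rates are separated by constants $\lambda_1<1<\lambda_2$. It is *dynamically coherent* if $E^{cs}_f=E^s_f\oplus E^c_f$ and $E^{cu}_f=E^c_f\oplus E^u_f$ are tangent to invariant foliations.

A coherent $f$ is *plaque expansive* if the following holds for some $\eta>0$. Let $(x_n)_{n\in\mathbb Z}$ and $(y_n)_{n\in\mathbb Z}$ satisfy
$$x_{n+1}\in W^c_\eta(fx_n),\qquad y_{n+1}\in W^c_\eta(fy_n),\qquad d(x_n,y_n)\le\eta ,$$
where $W^c_\eta$ denotes the $\eta$-ball in the center leaf. Then $x_0$ and $y_0$ lie in one local center leaf.

We call $f$ **strongly coherent** if $E^c_f$ is uniquely integrable and $f$ is dynamically coherent and plaque expansive. A *self orbit equivalence* of a flow is a homeomorphism taking oriented orbits to oriented orbits. A diffeomorphism of a unit tangent bundle $T^1S$ *induces* a mapping class of $S$ through its action on $\pi_1(T^1S)/\text{center}=\pi_1(S)$.

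### Previous results

Pujals' conjecture, formalized in [BW], said that up to finite lifts and iterates a transitive partially hyperbolic diffeomorphism in dimension three is modelled on a toral Anosov automorphism, a skew product, or the time-one map of an Anosov flow.

The main theorem of [BGP] disproves it. On certain 3-manifolds with Anosov flows, it gives volume preserving, stably ergodic, robustly transitive, absolutely partially hyperbolic diffeomorphisms with no iterate homotopic to the identity. Questions 4 and 5 of [BGP] ask whether these examples are dynamically coherent and plaque expansive. The best related results I know of are the following.

* Bonatti, Gogolev, Hammerlindl and Potrie [BGHP] showed that every mapping class of $S$ is induced by a conservative, stably ergodic example on $T^1S$. Their pseudo-Anosov examples are *not* dynamically coherent. They also realized groups of Dehn twists along tori transverse to an Anosov flow. They asked whether, in the transitive case, these can always be made volume preserving and robustly transitive.
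* Barthelmé, Fenley, Frankel and Potrie [BFFP] proved that a partially hyperbolic diffeomorphism of $T^1S$ is never dynamically coherent if the induced mapping class has a pseudo-Anosov component.
* Coherent examples with no iterate homotopic to the identity were built from non-transitive Anosov flows in [BPP, BZ]. They are not transitive. As noted in [BFP, §2], all known coherent examples associated with a transitive Anosov flow correspond to self orbit equivalences of finite order modulo the flow direction.
* Bowden and Massoni, with an appendix by Barthelmé, Fenley and Potrie [BM], realized self orbit equivalences of Anosov flows with orientable weak foliations by partially hyperbolic diffeomorphisms. Their smoothing does not control volume. Conversely, Fenley and Potrie [FP] showed that when $\pi_1$ has exponential growth, every chain-transitive partially hyperbolic diffeomorphism comes from a self orbit equivalence.

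### New results

A *multitwist* is a possibly empty product of powers of Dehn twists about disjoint curves. By Nielsen–Thurston theory, a mapping class has no pseudo-Anosov component exactly when some positive power of it is a multitwist.

**Theorem A.** *Let $S$ be an oriented surface of genus at least two and $\varphi$ an orientation preserving mapping class. The following are equivalent.*

1. *$\varphi$ has no pseudo-Anosov component.*
2. *$\varphi$ is induced by a dynamically coherent partially hyperbolic diffeomorphism of $T^1S$.*
3. *$\varphi$ is induced by a $C^\infty$ diffeomorphism of $T^1S$ that is volume preserving, absolutely partially hyperbolic, stably ergodic and robustly transitive, and that has a $C^1$ neighborhood consisting of strongly coherent diffeomorphisms.*

The implication (2)⇒(1) is [BFFP]. The new implication is (1)⇒(3).

Taking $\varphi$ to be a Dehn twist gives every conclusion of the main theorem of [BGP], together with robust dynamical coherence and plaque expansivity. To my knowledge these are the first counterexamples to Pujals' conjecture that are shown to be both transitive and dynamically coherent.

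The method also applies to the original examples.

**Theorem B.** *For all large $n$, the diffeomorphisms $D\rho_n\circ f_n$ and $h_n\circ f_n$ of $T^1S$ constructed in [BGP, Theorems 2.8 and 2.10] are strongly coherent. So are all their sufficiently $C^1$-small perturbations.*

This answers Questions 4 and 5 of [BGP] for the examples on unit tangent bundles. I do not decide coherence of their examples on graph manifolds.

**Theorem C.** *Every self orbit equivalence of a transitive Anosov flow on a 3-manifold is homotopic to a $C^\infty$ diffeomorphism that is volume preserving, absolutely partially hyperbolic, stably ergodic and robustly transitive.*

No orientability is assumed. The twist classes of [BGHP] contain self orbit equivalences by [BFP, Theorem A]. So Theorem C answers the question of [BGHP] above at the level of mapping classes. Together with [FP], it describes all homotopy classes in which such examples occur.

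**Corollary D.** *Let $M$ be a 3-manifold whose fundamental group has exponential growth. For a homotopy class of homeomorphisms of $M$, the following are equivalent.*

* (a) *It contains a chain-transitive partially hyperbolic diffeomorphism.*
* (b) *It contains a self orbit equivalence of a transitive Anosov flow.*
* (c) *It contains a diffeomorphism as in Theorem C.*

The implication (a)⇒(b) uses the preprint [FP]. Theorems A–C use only published results.

Two ideas drive the proofs. The first is that mixing lets us correct a Jacobian while almost fixing the weak stable directions (§4). The second is that a multitwist stretches a geodesic segment by a bounded amount at each iteration. A point that advances fast enough therefore passes every marked point of its geodesic, as in the puzzle of the ant on a rubber rope. This prevents center curves from branching (§§5–6).

## 2. Transverse diffeomorphisms

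In §§2–4, $X^t$ is a volume preserving Anosov flow on a 3-manifold $M$, with generator $X$ and splitting $E^s\oplus\mathbb RX\oplus E^u$. Its weak bundles $E^{cs}$ and $E^{cu}$ are $C^1$ [HK].

Following [BGHP], call a diffeomorphism $g$ *transverse* if
$$Dg(E^u)\cap E^{cs}=0,\qquad Dg(E^{cu})\cap E^s=0 .$$
Then $E^{cu}\cap Dg^{-1}E^{cs}$ is a line, spanned by a unique vector $X+v^u$ with $v^u\in E^u$. Its image has the form
$$Dg(X+v^u)=\kappa X+v^s,\qquad v^s\in E^s,\quad \kappa\neq0 .$$
Call $g$ *positive* if $\kappa>0$. Transversality is $C^1$-open, and the sign of $\kappa$ is constant along paths of transverse diffeomorphisms.

The next lemma is the criterion of [BGHP, §2], with a statement about orientation added.

**Lemma 2.1.** *Let $g$ be transverse and positive. For all large $a,b$, the map $F=X^agX^b$ is absolutely partially hyperbolic and preserves the orientation of its center bundle. As $a,b\to\infty$, its three bundles converge uniformly to those of the flow.*

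*Proof.* The map $DX^b$ takes the cone $\{|v^{cs}|\le|v^u|\}$ to a thin cone about $E^u$. The image of this thin cone under $Dg$ is uniformly transverse to $E^{cs}$, so $DX^a$ takes it to a thin cone about $E^u$. In the same way, $DF^{-1}$ takes the complementary cone to a thin cone about $E^{cs}$.

The cone criterion gives a dominated splitting $E^{cs}_F\oplus E^u_F$ that converges to $E^{cs}\oplus E^u$. The expansion on $E^u_F$ tends to infinity.

For $v\in E^{cs}_F$, the angles of $DX^bv$ and $DFv$ with $E^u$ are bounded below. The norms of these vectors are therefore comparable to those of their $E^{cs}$-components. Since $DX^t|_{E^{cs}}$ is bounded for $t\ge0$, the norm of $DF|_{E^{cs}_F}$ is bounded independently of $a,b$. Applying the same argument to $F^{-1}$ gives absolute partial hyperbolicity and convergence of all three bundles.

Let $Y$ span $E^c_F$ and have $X$-component $1$. Then $DX^bY$ has $X$-component $1$ and spans
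$$DX^bE^{cu}_F\cap Dg^{-1}DX^{-a}E^{cs}_F .$$
So $DX^bY$ converges to $X+v^u$. Hence the $X$-component of $DF(Y)$ is $\kappa+o(1)>0$. ∎

**Lemma 2.2.** *A $C^\infty$ volume preserving partially hyperbolic diffeomorphism of $M$ is a $C^1$ limit of $C^\infty$ volume preserving diffeomorphisms that are stably ergodic and robustly transitive.*

*Proof.* This combination of known results is pointed out in [Y]. By [BB], a $C^1$-small conservative perturbation makes the volume integral of $\log\|Df|_{E^c_f}\|$ nonzero. This condition is open, and by [Av] the perturbation can be taken $C^\infty$.

By [HHU], accessibility is $C^1$-open and $C^\infty$-dense among conservative systems with one-dimensional center, and it implies ergodicity for $C^2$ maps. A further perturbation is therefore accessible and stably ergodic, with nonzero center exponent. By [Y, Theorem F], a $C^2$ conservative accessible partially hyperbolic diffeomorphism with one-dimensional center and nonzero center exponent is $C^1$-robustly transitive. ∎

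## 3. Smoothing a self orbit equivalence

**Proposition 3.1.** *Every self orbit equivalence $\beta$ of $X^t$ is homotopic to a positive transverse $C^\infty$ diffeomorphism.*

For orientable weak foliations, transverse smoothings are due to Bowden and Massoni [BM]. Another route is to combine the path-connectedness theorem of Gu and Shi [GS] with [BGHP]. We give a direct proof that also yields positivity.

*Proof.* **Step 1: coordinates.** Write $\beta X^t(x)=X^{\alpha(x,t)}\beta(x)$. Replace $\beta$ by the homotopic self orbit equivalence
$$x\mapsto X^{\int_0^1\alpha(x,s)\,ds}\beta(x).$$
By the cocycle identity, its derivative along the flow is $\alpha(x,1)X$. We keep the names $\beta$ and $\alpha$ for the new map and its cocycle.

Use $C^1$ flow boxes $(y,z,t)$ in which $X=\partial_t$, the function $y$ is constant on weak stable plaques, and $z$ is constant on weak unstable plaques. Since $\beta$ preserves both weak foliations, in such source and target boxes it has the form
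$$(y,z,t)\mapsto\big(a(y),\,b(z),\,c(y,z,t)\big).$$
Here $a$ and $b$ are strictly monotone, and $\partial_tc$ is continuous and at least some $c_0>0$.

**Step 2: doubling.** On compact subintervals, $a$ and $b$ have the following property.

> For each $K$ there is $K'$ such that, for intervals $I\subset J$ with $|J|\le K|I|$, the image of $J$ is at most $K'$ times as long as the image of $I$.

To prove it, apply $\beta$ and then slide along orbits, with zero sliding time at $x$. This defines homeomorphisms of strong unstable leaves $\beta_x:W^u(x)\to W^u(\beta x)$. They depend continuously on $x$ and satisfy
$$\beta_{X^tx}\circ X^t=X^{\alpha(x,t)}\circ\beta_x .$$

Let $I\subset J$ be short unstable arcs with $x\in J$ and $|J|\le K|I|$. Choose $t\ge0$ with $|X^tJ|=1$. By bounded distortion, $|X^tI|$ has a positive lower bound depending only on $K$. By compactness, the images of $X^tI$ and $X^tJ$ under $\beta_{X^tx}$ have lengths between positive constants depending only on $K$. Bounded distortion for $X^{-\alpha(x,t)}$ now bounds $|\beta_xJ|/|\beta_xI|$.

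The coordinate $y$ is bi-Lipschitz on short unstable arcs, so this proves the property for $a$. Reversing time proves it for $b$.

**Step 3: gluing mollifications.** Choose finitely many source boxes $(y_i,z_i,t_i)$ covering $M$, corresponding target boxes $(y_i',z_i',t_i')$, and a subordinate smooth partition of unity $(\chi_i)$. Let $a_i,b_i,c_i$ be the components of $\beta$.

Mollify these at scale $r$ to obtain $a_i^r,b_i^r,c_i^r$. In each variable use the rescaling of a fixed smooth probability kernel supported in $[-1,1]$ and positive on $[-\frac12,\frac12]$. All estimates below are uniform as $r\to0$.

Define $g(x)$ as the solution $p$ near $\beta(x)$ of
$$
\begin{aligned}
\textstyle\sum_i\chi_i(x)\,\big(y_i'(p)-a_i^r(y_i(x))\big)&=0,\\
\textstyle\sum_i\chi_i(x)\,\big(z_i'(p)-b_i^r(z_i(x))\big)&=0,\\
\textstyle\sum_i\chi_i(x)\,\big(t_i'(p)-c_i^r(x)\big)&=0 .
\end{aligned}\tag{3.1}
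$$
Here, near the given $x$, we first change signs of coordinates so that the $y_i'$ all increase in the same transverse direction, the $z_i'$ do too, and all $a_i,b_i$ are increasing. Another such choice only multiplies an equation by $-1$. Thus the system is globally defined without any orientability assumption.

The derivative of (3.1) in $p$ is uniformly invertible. Indeed, its first two components have common kernel $\mathbb RX$, and the third takes the value $1$ on $X$. At $p=\beta(x)$ the left sides tend to zero. By the implicit function theorem, $g$ is well defined and $C^1$ for small $r$, and $g\to\beta$ uniformly.

**Step 4: the derivative of $g$.** Fix $x$ and consider the indices with $x\in\operatorname{supp}\chi_i$. By Step 2, and because coordinate changes are bi-Lipschitz, the lengths of the intervals $a_i([y_i(x)-r,y_i(x)+r])$ are all comparable to one number $\lambda=o(1)$. Step 2 also gives, at $y_i(x)$,
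$$|a_i^r-a_i|=O(\lambda),\qquad (a_i^r)'\asymp\lambda/r .$$

The numbers $y_i'(gx)-y_i'(\beta x)$ have one sign and comparable sizes. By (3.1) their weighted mean is $O(\lambda)$, so each is $O(\lambda)$. Differentiating the first equation therefore gives
$$\textstyle\sum_i\chi_i\,g^*dy_i'=\sum_i\chi_i\,(a_i^r)'\,dy_i+O(\lambda).$$

Let $\eta^u$ and $\eta^s$ be local unit covectors with kernels $E^{cs}$ and $E^{cu}$. The last equation and its analogue for $z$ say that
$$g^*\eta^u=A\,(\eta^u+O(r)),\qquad g^*\eta^s=B\,(\eta^s+O(r)),\tag{3.2}$$
where $A$ and $B$ are nonzero and $o(1/r)$. The third equation gives
$$\textstyle\sum_i\chi_i\,g^*dt_i'=\sum_i\chi_i\,dc_i^r+o(1).$$
Here $dc_i^r(X)\ge c_0$, and $\|dc_i^r\|=o(1/r)$ by uniform continuity of $c_i$. Consequently
$$v=X+O(r)\quad\Longrightarrow\quad Dg\,v=\kappa' X+o(1)\ \text{ with }\ \kappa'\ge c_0/2 .\tag{3.3}$$

By (3.2), the line $\ker g^*\eta^u\cap\ker g^*\eta^s$ is spanned by a vector $X+O(r)$. This line contains $\ker Dg$, so (3.3) shows that $Dg$ is invertible. Thus $g$ is a covering map homotopic to a homeomorphism, and hence a diffeomorphism.

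Also by (3.2), $Dg(E^u)\cap E^{cs}=0$, and $E^{cu}\cap Dg^{-1}E^{cs}$ is spanned by a vector $X+O(r)$. By (3.3), the image of this vector has positive $X$-component. So $g$ is transverse and positive. Finally, approximate $g$ in $C^1$ by a $C^\infty$ diffeomorphism. ∎

## 4. Correcting the Jacobian

**Proposition 4.1.** *Suppose $X^t$ is mixing for its invariant probability volume $\mu$. Every transverse $C^\infty$ diffeomorphism is joined, by a path of transverse $C^\infty$ diffeomorphisms, to one that preserves $\mu$.*

Write $u_t=u\circ X^t$ for a function $u$. All limits in this section are uniform as $t\to+\infty$.

A *box* is a smooth chart $Q\cong[0,1]\times[0,1]^2$, with coordinates $(y,z)$, in which $\mu$ is a constant multiple of Lebesgue measure and $\partial_y$ is transverse to $E^{cs}$. For $i=1$ or $2$, let
$$Z=\partial_{z_i}+a\,\partial_y$$
be the field of this form tangent to $E^{cs}$. The function $a$ is $C^1$.

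**Lemma 4.2.** *Let $u\in C^\infty(M)$ have mean zero and let $w\in C^\infty(Q)$. Put*
$$P_t(y,z)=\int_0^y(wu_t)(y',z)\,dy'.$$
*Then $P_t\to0$, and $ZP_t(y,z)=(awu_t)(0,z)+o(1)$.*

*Proof.* Write $Z=bX+Z^s$, with $b$ continuous and $Z^s\in E^s$. Then $Zu_t=b\,(Xu)_t+o(1)$. Substituting $\partial_{z_i}=Z-a\partial_y$ under the integral and integrating by parts gives
$$ZP_t=(awu_t)(0,z)+\int_0^y\big[(Zw+w\,\partial_ya)\,u_t+w\,Zu_t\big]\,dy'.\tag{4.1}$$
So the functions $P_t$, $t\ge0$, are uniformly Lipschitz. By Fubini's theorem and mixing they tend weakly to zero. Hence they tend to zero uniformly.

By uniform approximation, this last conclusion also holds for continuous $w$. Apply it to $u$ and to $Xu$, which also has mean zero. It shows that the integral in (4.1) tends to zero. ∎

*Proof of Proposition 4.1.* Let $g$ be transverse and write $g^*\mu=(1+u)\mu$. Then $u$ has mean zero and $1+u>0$. For large $t$ we construct a diffeomorphism $k$ such that

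* (K1) $k^*\mu=(1+u_t)\mu$;
* (K2) $k\to\mathrm{id}$, the derivatives $Dk^{\pm1}$ stay bounded, and $Dk(v)\to v$ uniformly for unit vectors $v\in E^{cs}$.

The construction uses triangular maps, as in the local form of Moser's argument [Mo].

Choose boxes $Q_1,\dots,Q_n$ and a partition of unity $(\chi_j)$ supported in their interiors. Fix a smooth function $\zeta$ with integral $1$ and compact support in $(0,1)$. In $Q_j$ put
$$e_j(y,z)=\zeta(y)\int_0^1(\chi_ju_t)(y',z)\,dy',$$
and extend by zero. Since $\chi_j$ vanishes near $\partial Q_j$, Lemma 4.2 at $y=1$ shows that $e_j\to0$ in $C^1$. For $0\le j\le n$ set
$$\theta_j=\sum_{l\le j}\chi_l,\qquad \sigma_j=1+\theta_ju_t+\sum_{l>j}e_l .$$
For large $t$, the $\sigma_j$ lie between fixed positive constants. We have $\sigma_n=1+u_t$, and $\sigma_0\to1$ in $C^1$.

The difference $\sigma_j-\sigma_{j-1}=\chi_ju_t-e_j$ is supported in the interior of $Q_j$ and has zero integral on each $y$-segment. In particular, every $\sigma_j$ has mean one. Also, the two embeddings of $Q_j$
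$$\Phi(y,z)=\Big(\int_0^y\sigma_j\,dy',\,z\Big),\qquad \Psi(y,z)=\Big(\int_0^y\sigma_{j-1}\,dy',\,z\Big)$$
have the same image and agree near $\partial Q_j$. So $k_j=\Psi^{-1}\Phi$ extends by the identity to a diffeomorphism of $M$, and $k_j^*(\sigma_{j-1}\mu)=\sigma_j\mu$.

By Lemma 4.2, $\Phi$ and $\Psi$ tend to the identity, and their derivatives and inverse derivatives are bounded. Since $\theta_j=\theta_{j-1}$ on $\{y=0\}$, both $D\Phi(Z)$ and $D\Psi(Z)$ equal
$$\partial_{z_i}+\big(a(y,z)+(a\theta_ju_t)(0,z)\big)\,\partial_y+o(1).$$
The map $k_j$ preserves $z$ and tends to the identity. Hence $Dk_j(Z)=Z\circ k_j+o(1)$, and $k_j$ satisfies (K2).

Next solve $\operatorname{div}_\mu\nabla h=\sigma_0-1$. By Schauder estimates, $\nabla h\to0$ in $C^1$. Let $k_0$ be the time-one map of the time-dependent field $\nabla h/((1-s)\sigma_0+s)$, $s\in[0,1]$. Then $k_0^*\mu=\sigma_0\mu$, and $k_0\to\mathrm{id}$ in $C^1$.

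Property (K2) is preserved by composition. So $k=k_0k_1\cdots k_n$ satisfies (K1) and (K2).

By (K1), the map $g'=g\,X^t\,k^{-1}$ preserves $\mu$. By (K2), the angle between $Dk^{-1}E^u$ and $E^{cs}$ is bounded below, and so is the angle between $Dk^{-1}E^{cu}$ and $E^s$. Therefore
$$DX^tDk^{-1}E^u\to E^u,\qquad DX^tDk^{-1}E^{cu}\to E^{cu}.$$
Since $g$ is fixed and transverse, $g'$ is transverse for large $t$.

Finally, run the same construction with $su$ in place of $u$, for $s\in[0,1]$. The estimates are uniform in $s$. The map $k$ depends continuously on $s$ and is the identity at $s=0$. This joins $g'$ to $gX^t$ through transverse maps, and $s\mapsto gX^{st}$ joins $gX^t$ to $g$. ∎

**Proof of Theorem C.** By Asaoka [As], a transitive Anosov flow on a 3-manifold is orbit equivalent to a $C^\infty$ volume preserving Anosov flow. Homeomorphisms of 3-manifolds are homotopic to diffeomorphisms, so we may take the equivalence homotopic to the identity. We may thus assume that the flow preserves a volume.

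Make a smooth time change so that two periods are rationally independent. The new flow is Anosov, preserves a volume, and is not a constant-time suspension. It is therefore mixing [An]. Now apply Propositions 3.1 and 4.1, then Lemmas 2.1 and 2.2. The last perturbation keeps the homotopy class and absolute partial hyperbolicity. ∎

**Proof of Corollary D.** Theorem C is (b)⇒(c), and (c)⇒(a) is immediate. Suppose $f$ is as in (a). By [FP, Theorem A], $fh=h\beta$, where $h$ is homotopic to the identity and $\beta$ is a self orbit equivalence of a transitive topological Anosov flow. That flow is orbit equivalent to a smooth Anosov flow [Sh], by an equivalence that we may again take homotopic to the identity. Since $f$ is homotopic to $\beta$, this gives (b). ∎

## 5. Multitwists acting on geodesics

From now on $S=\Gamma\backslash\mathbb H^2$ and $X^t$ is the geodesic flow. We work in $T^1\mathbb H^2$ with the Sasaki metric. The projection $\pi:T^1\mathbb H^2\to\mathbb H^2$ is 1-Lipschitz and is isometric on each orbit. Write $p\preceq q$ if $q=X^tp$ with $t\ge0$.

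For $v\in T^1\mathbb H^2$, let $v^-$ and $v^+$ be the endpoints of its geodesic. Let $v^\perp$ be the endpoint of the ray from $\pi v$ perpendicular to $v$ on its left. The map $v\mapsto(v^-,v^+,v^\perp)$ identifies $T^1\mathbb H^2$ with the positively ordered triples in $\partial\mathbb H^2$.

Lift a representative of $\varphi$ to $\mathbb H^2$, and let $\tau$ be its boundary homeomorphism. Define
$$\beta(a,b,c)=(\tau a,\tau b,\tau c).$$
This is the classical action on triples; see [Gr]. It preserves $\preceq$, and it descends to a self orbit equivalence of $T^1S$ that induces $\varphi$.

Assume that $\varphi^m$ is a multitwist about disjoint closed geodesics, for some $m\ge1$. Call the lifts of these geodesics *walls*. Then $\tau^m$ is the boundary map of a lift $\psi$ of a multitwist diffeomorphism supported in disjoint collars. In particular, $\tau^m$ permutes the walls. Choose constants as follows.

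* At most $N$ walls meet any closed ball of radius $2$.
* On the closure of each component of the complement of the walls, each of $\psi^{\pm1}$ is within distance $C_1$ of an isometry.
* $d(\pi\beta^{\pm m}v,\psi^{\pm1}\pi v)\le C_2$ for all $v$.

The constant $C_1$ exists because, in each such component, $\psi^{\pm1}$ agrees with a deck transformation outside the collars. The other two exist by equivariance and cocompactness. Put
$$C_*=2C_1(3N+1)+2C_2 .$$

**Lemma 5.1.** *Let $v,w$ lie on one orbit with $d(v,w)\le1$, and put $L_j=d(\beta^{mj}v,\beta^{mj}w)$. Then $|L_{j+1}-L_j|\le C_*$ for all $j\in\mathbb Z$.*

*Proof.* Say that a side of a wall *holds* a vector $p$ if its open arc at infinity contains at least two of $p^-,p^+,p^\perp$. At most one side holds $p$. This relation is equivariant under $\tau^m$ and $\beta^m$.

If $\pi p$ is at distance $d>1$ from a wall, then the side containing $\pi p$ holds $p$. Indeed, the other side has visual angle $2\arcsin(1/\cosh d)<\pi/2$ from $\pi p$, while the three points are at mutual visual angles at least $\pi/2$.

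Consider the walls that meet the segment $[\pi\beta^{mj}v,\pi\beta^{mj}w]$. At most $2N$ of them come within distance $1$ of an endpoint. If $W$ is any other, its two sides hold $\beta^{mj}v$ and $\beta^{mj}w$ respectively. So the two sides of $\tau^{-mj}W$ hold $v$ and $w$ respectively. This forces $d(\pi v,\tau^{-mj}W)\le2$, since otherwise one side would hold both vectors. Hence the segment meets at most $3N$ walls.

These walls cut the segment into at most $3N+1$ pieces. On each piece, $\psi^{\pm1}$ changes the distance between the endpoints by at most $2C_1$. The triangle inequality and the definition of $C_2$ give $L_{j\pm1}\le L_j+C_*$. ∎

Fix $\Delta>C_*$. Call a pair $(p,q)$ *advancing* if
$$X^\Delta\beta p\preceq q\qquad\text{and}\qquad X^\Delta p\preceq\beta^{-1}q .$$
A sequence $(p_n)$ is advancing if every pair $(p_n,p_{n+1})$ is. In that case $\beta^{-n}p_n=X^{t_n}p_0$ for an increasing sequence $(t_n)$.

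**Lemma 5.2.** *If $(p_n)_{n\ge0}$ is advancing, then $t_n\to+\infty$. If $(p_n)_{n\le0}$ is advancing, then $t_n\to-\infty$ as $n\to-\infty$.*

*Proof.* Since $\beta$ preserves order, $X^\Delta\beta^mp_n\preceq p_{n+m}$. Suppose $t_n\to t_\infty<\infty$, and put $w=X^{t_\infty}p_0$. Then $p_n\preceq\beta^nw$ for all $n$.

For all large $n$ divisible by $m$, Lemma 5.1 applies to $v=\beta^{-n}p_n$ and $w$. It gives
$$d(p_{n+m},\beta^{n+m}w)\le d(\beta^mp_n,\beta^{n+m}w)-\Delta\le d(p_n,\beta^nw)-(\Delta-C_*).$$
Nonnegative numbers cannot decrease by a fixed amount forever. The second assertion follows in the same way from $p_{n-m}\preceq X^{-\Delta}\beta^{-m}p_n$. ∎

Fix a universal $\delta_0>0$ with the following property. If $d(p,q)\le\delta_0$, then, seen from $\pi p$, the point $q^+$ is within angle $\pi/4$ of $p^+$, and $q^-$ is within angle $\pi/4$ of $p^-$.

**Lemma 5.3.** *Let $(p_n)$ and $(q_n)$ be advancing, with $d(p_n,q_n)\le\delta_0$. If they are defined for all $n\ge0$, then $p_0^+=q_0^+$. If they are defined for all $n\le0$, then $p_0^-=q_0^-$.*

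*Proof.* Suppose $p_0^+\ne q_0^+$. These two points lie in an arc that contains neither $p_0^-$ nor $q_0^-$. After exchanging the sequences if necessary, $q_0^+$ therefore lies to the left of the geodesic of $p_0$. Then $w=(p_0^-,p_0^+,q_0^+)$ is a point on the orbit of $p_0$.

By Lemma 5.2, for large $n$,
$$(p_n^-,p_n^+,q_n^+)=\beta^nw\preceq p_n .$$
So the foot of the perpendicular from $q_n^+$ to the geodesic of $p_n$ lies behind $\pi p_n$. Seen from $\pi p_n$, the angle between $p_n^+$ and $q_n^+$ is then at least $\pi/2$. This contradicts the choice of $\delta_0$.

For the second assertion, use $w=(p_0^-,p_0^+,q_0^-)$ and let $n\to-\infty$. ∎

## 6. A criterion for coherence

### Universal constants

The following choices use only the homogeneous geometry of $T^1\mathbb H^2$. They do not depend on $S$.

Let $\theta_x^\pm(v)$ be the signed angle at $\pi x$ from $x^\pm$ to $v^\pm$. Orient $E^u$ and $E^s$ so that, at $x$, $d\theta_x^+$ is positive on $E^u$ and $d\theta_x^-$ is positive on $E^s$. Choose positive constants $r\le\delta_0/2$, $K$, $\nu$ and $\varepsilon_1$ so that the following hold on each ball $B(x,2r)$.

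* The functions $\theta_x^\pm$ are $K$-Lipschitz.
* $d\theta_x^+\ge\nu$ on unit vectors within angle $\varepsilon_1$ of the positive direction of $E^u$. The same holds for $d\theta_x^-$ and $E^s$.

Next choose
$$0<\delta<\min\Big\{\frac1{100},\ \frac{\delta_0}3,\ r,\ \frac{\nu r}{4K}\Big\}.$$
Take $\delta$ so small that, if $v$ is within $\delta$ of an orbit, then orthogonal projection onto the corresponding oriented geodesic has positive derivative in the direction $v$.

Finally, choose $\varepsilon\le\varepsilon_1$ from the shadowing lemma [KH, §18.1], applied to one fixed closed surface and lifted. Every unit speed $C^1$ curve $c:\mathbb R\to T^1\mathbb H^2$ with $\angle(c',X)<\varepsilon$ is then $\delta$-shadowed, up to increasing reparametrization, by an orbit $o(c)$. This orbit is determined by the forward and backward limit points of $\pi c$.

### The criterion

Let $\varphi$, $\beta$ and $C_*$ be as in §5, and let $G$ be a $C^1$ diffeomorphism of $T^1S$ that induces $\varphi$. Lift $G$ to $T^1\mathbb H^2$ so that it induces the same automorphism of $\Gamma$ as $\beta$. We use the same letter for a map and its lift.

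Let $R(G)$ be the supremum of
$$\max\{d(\pi\beta p,\pi q),\ d(\pi p,\pi\beta^{-1}q)\}$$
over all $p,q,z$ with $d(p,z)\le\delta$ and $d(q,Gz)\le\delta$. By cocompactness, $R(G)$ is finite and upper semicontinuous in $G$.

**Proposition 6.1.** *Suppose that $f=X^TGX^T$ is partially hyperbolic and satisfies the following conditions.*

* (i) *The bundles $E^s_f$ and $E^u_f$ make angles less than $\varepsilon$ with $E^s$ and $E^u$. For $|s|\le T$, the bundle $DX^s(E^c_f)$ makes an angle less than $\varepsilon$ with $\mathbb RX$.*
* (ii) *$Df$ preserves the orientation of $E^c_f$ given by $X$.*
* (iii) *$T>C_*+R(G)+6\delta$.*

*Then $f$ and all sufficiently $C^1$-close diffeomorphisms are strongly coherent.*

*Proof.* For fixed $T$ the hypotheses are $C^1$-open, so it suffices to treat $f$. We use §5 with
$$\Delta=T-R(G)-3\delta>C_*.$$

A *center curve* is a complete, unit speed, positively oriented curve tangent to $E^c_f$. By Peano's theorem, every point and every arc tangent to $E^c_f$ lies on a center curve.

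If $c$ is a center curve, then so is $f(c)$ after reparametrization, by (ii). Since $f$ is at bounded distance from $\beta$, it acts on endpoints by $\tau$. Thus $o(fc)=\beta\,o(c)$.

**Step 1: $f$ advances.** *Suppose $x\in c$, $p\in o(c)$ and $q\in o(fc)$, with $d(p,x)\le2\delta$ and $d(q,fx)\le2\delta$. Then $(p,q)$ is advancing.*

By (i), each curve $X^sc$ with $|s|\le T$ is $\delta$-shadowed by an orbit. It has the same endpoints as $c$, so that orbit is $o(c)$. Choose $p'=X^{T'}p$ within $\delta$ of $X^Tx$.

Since $d(\pi x,\pi X^Tx)=T$, we have $|T'|\ge T-3\delta>3\delta$. By the choice of $\delta$, the projection of $\pi X^sx$ onto the geodesic of $o(c)$ moves forward for $0\le s\le T$. This gives $T'\ge-3\delta$. Hence $T'\ge T-3\delta$.

Similarly there is $q'=X^{-T''}q$ within $\delta$ of $X^{-T}fx=G(X^Tx)$, with $T''\ge T-3\delta$. The points $q'$ and $\beta p'$ lie on one orbit. Writing $R=R(G)$, the definition of $R(G)$ gives
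$$X^{-R}\beta p'\preceq q',\qquad X^{-R}p'\preceq\beta^{-1}q'.$$
Therefore
$$X^\Delta\beta p\preceq X^\Delta\beta p'\preceq q,\qquad X^\Delta p\preceq X^{-R}p'\preceq\beta^{-1}q'\preceq\beta^{-1}q .$$

**Step 2: endpoint maps.** Let $c$ and $c'$ be center curves through $x$. For $n\in\mathbb Z$, choose $p_n\in o(f^nc)$ and $q_n\in o(f^nc')$ within $\delta$ of $f^nx$. Step 1 and Lemma 5.3 give $o(c)=o(c')$.

We may therefore define $\xi^+(x)$ and $\xi^-(x)$ as the forward and backward endpoints of $o(c)$. These maps are $\Gamma$-equivariant and constant on center curves. They satisfy
$$\xi^\pm\circ f=\tau\circ\xi^\pm .$$

If $y$ lies in the strong stable leaf of $x$ for $f$, then $d(f^nx,f^ny)\le\delta$ for all large $n$. Applying Lemma 5.3 to the tails of the corresponding sequences gives $\xi^+(y)=\xi^+(x)$. Likewise, $\xi^-$ is constant on strong unstable leaves of $f$.

The maps $\xi^\pm$ are continuous. To see this, let $x_j\to x$. Choose center curves $c_j$ through $x_j$ and points $p_j\in o(c_j)$ within $\delta$ of $x_j$. Any subsequence has a further subsequence along which $c_j$ converges to a center curve $c$ through $x$, and $p_j$ converges to some $p$. The curve $c$ stays within $\delta$ of the orbit of $p$. So that orbit and $o(c)$ have the same underlying geodesic. Their orientations agree, because both contain vectors within $\delta$ of $x$. Thus $\xi^\pm(x_j)\to\xi^\pm(x)$.

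**Step 3: local injectivity.** *The map $\xi^+$ is injective on each strong unstable arc of $f$ of length at most $r$. The same holds for $\xi^-$ on strong stable arcs.*

Consider a positively oriented unstable arc of length $l\le r$ that starts at $x$. For each point $y$ of the arc, $\xi^+(y)=p^+$ for some $p$ within $\delta$ of $y$. So, seen from $\pi x$, the values of $\xi^+$ on the arc stay within angle $\pi/4$ of $x^+$. Between the endpoints of the arc, this angle increases by at least $\nu l-2K\delta$. That quantity is positive if $l\ge r/2$.

Every unstable arc of length at least $r/2$ can be cut into arcs with lengths in $[r/2,r]$. Along such an arc, a continuous lift of $\xi^+$ to the universal cover of $\partial\mathbb H^2$ therefore takes different values at the two endpoints.

Now suppose that $\xi^+$ has equal values at the endpoints of a nontrivial unstable arc $J$ of length at most $r$. Then $\xi^+|_J$ is a loop contained in a proper arc of the circle, so it is null-homotopic. Since $\xi^+f^n=\tau^n\xi^+$, the path $\xi^+|_{f^nJ}$ is also a null-homotopic loop. For large $n$ this contradicts the previous paragraph. The proof for $\xi^-$ uses $f^{-1}$.

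**Step 4: foliations.** Let $c$ be any center curve through $x$. The union $W^s_{\rm loc}(c)$ of the local strong stable leaves through a short arc of $c$ about $x$ is a $C^1$ surface tangent to $E^{cs}_f$ [BI, Proposition 3.1].

By transversality, every $y$ close enough to $x$ is joined by a short unstable arc to a point $y'\in W^s_{\rm loc}(c)$. In turn, $y'$ is joined by a short stable arc to a point $y''$ on the local arc of $c$. The required closeness is uniform in $x$ and $c$.

We have $\xi^+(y')=\xi^+(y'')=\xi^+(x)$. By Step 3, $\xi^+(y)=\xi^+(x)$ holds exactly when $y=y'$. So near $x$, the level set of $\xi^+$ through $x$ is exactly $W^s_{\rm loc}(c)$.

The level sets of $\xi^+$ are thus locally disjoint $C^1$ graphs of uniform size, tangent to the continuous plane field $E^{cs}_f$. They form a foliation that is invariant under $f$ and $\Gamma$. The level sets of $\xi^-$ give the center-unstable foliation. Hence $f$ is dynamically coherent.

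If $\xi^+(y)=\xi^+(x)$ and also $\xi^-(y)=\xi^-(x)$, then Step 3 gives $y=y'=y''$. We have proved:

> (∗) If $y$ is close to $x$ and $\xi^\pm(y)=\xi^\pm(x)$, then $y$ lies on the local arc of every center curve through $x$.

Since $\xi^\pm$ are constant on center curves, (∗) shows that $E^c_f$ is uniquely integrable.

**Step 5: plaque expansivity.** Take sequences $(x_n)$ and $(y_n)$ in $T^1S$ as in the definition, with $\eta\le\delta$. Lift $x_0$ and $y_0$ to points at distance at most $\eta$, and lift the remaining points using $f^{\pm1}$ and the center plaques. If $\eta$ is small in terms of the injectivity radius and the Lipschitz constants of $f^{\pm1}$, the lifted sequences remain $\eta$-close.

Let $c$ and $c'$ be the center curves through $x_0$ and $y_0$. Then $x_n\in f^nc$ and $y_n\in f^nc'$. Choose $p_n\in o(f^nc)$ and $q_n\in o(f^nc')$ within $\delta$ of $x_n$ and $y_n$ respectively.

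We have $d(p_{n+1},fx_n)\le2\delta$ and $d(q_{n+1},fy_n)\le2\delta$, so both sequences are advancing by Step 1. Also $d(p_n,q_n)\le3\delta<\delta_0$. Lemma 5.3 gives $\xi^\pm(x_0)=\xi^\pm(y_0)$, and (∗) completes the proof. ∎

## 7. Proofs of Theorems A and B

**Proof of Theorem A.** The implication (3)⇒(2) is immediate, and (2)⇒(1) is the theorem of [BFFP] stated in §1.

Assume (1), and let $\beta$ be as in §5. The geodesic flow is mixing for Liouville measure. Propositions 3.1 and 4.1 give a volume preserving, positive, transverse diffeomorphism $g$ homotopic to $\beta$.

By Lemma 2.1 there is $t_1$ with the following property. For all $a,b\ge t_1$, the map $X^agX^b$ is absolutely partially hyperbolic, preserves the center orientation, and has bundles at angle less than $\varepsilon$ from those of the flow. Put
$$G=X^{t_1}gX^{t_1},\qquad f=X^TGX^T,\qquad\text{where } T>C_*+R(G)+6\delta .$$
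For $|s|\le T$, the bundle $DX^s(E^c_f)$ is the center bundle of
$$X^sfX^{-s}=X^{t_1+T+s}\,g\,X^{t_1+T-s}.$$
So all hypotheses of Proposition 6.1 hold. Thus $f$ has a $C^1$ neighborhood of strongly coherent, absolutely partially hyperbolic diffeomorphisms that induce $\varphi$. By Lemma 2.2, this neighborhood contains a diffeomorphism satisfying (3). ∎

**Proof of Theorem B.** We recall the construction in [BGP, §2]. The surface carries hyperbolic metrics in which a fixed simple closed geodesic has length $\ell_n\to0$. The Dehn twist $\rho_n$ is supported in a collar $0\le x\le1$ with metric $dx^2+\cosh^2(x)\,dy^2$. In the collar it is
$$(x,y)\mapsto(x,\ y+\ell_n\rho(x)),$$
where $\rho$ is a fixed function increasing from $0$ to $1$. Its lifts $\psi_n$ to $\mathbb H^2$ are $(1+o(1))$-bi-Lipschitz.

The examples are $G_nX^1$, where $G_n$ is the projectivized derivative $D\rho_n$ or its conservative modification $h_n$. In both cases the lift satisfies $\pi G_n=\psi_n\pi$, and $G_n$ is the identity on $T^1S$ outside the collar.

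By [BGP, Proposition 2.9 and the proof of Theorem 2.10], $DG_n$ is asymptotically isometric and asymptotically preserves each of the three Anosov bundles. So, in the invariant frame of $E^s\oplus\mathbb RX\oplus E^u$, the matrix of $DG_n$ tends uniformly to the identity. The signs on the diagonal are positive by connectedness, since $G_n$ is the identity outside the collar.

We apply Proposition 6.1 with $T=\frac12$ and $m=1$ to the conjugate map $X^{1/2}G_nX^{1/2}$. For $|s|\le\frac12$, the matrix of $D(X^{1/2+s}G_nX^{1/2-s})$ tends uniformly to $\operatorname{diag}(e^{-1},1,e)$. Since $\varepsilon$ is universal, the cone criterion gives (i) and (ii) for large $n$.

For (iii), the collar lemma shows that $N$ stays bounded. The formula for $\rho_n$ lets us take $C_1=\ell_n\cosh1$, which tends to zero.

We may also take $C_2\to0$. Let $\beta_n$ be the map on triples defined by $\psi_n$, and let $(v_n)$ be any sequence of vectors. Composing on both sides with orientation preserving isometries, we may assume that $v_n=v$ is fixed and $\psi_n(\pi v)=\pi v$. Any subsequence of $(\psi_n)$ has a further subsequence converging to a rotation about $\pi v$. By the Morse lemma, the boundary maps converge too. Hence $\pi\beta_nv\to\pi v$. The same argument applies to the inverses.

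It follows that $C_*\to0$. Moreover, $\pi G_n=\psi_n\pi$ and the triangle inequality give $R(G_n)\le2\delta+o(1)$. Since $\delta<1/100$,
$$C_*+R(G_n)+6\delta\le8\delta+o(1)<\tfrac12$$
for large $n$. This is (iii), and Proposition 6.1 proves the theorem. ∎

## References

Numbered statements refer to the arXiv versions where these exist.

[An] D. V. Anosov, *Geodesic flows on closed Riemannian manifolds of negative curvature*, Proc. Steklov Inst. Math. 90 (1967).

[As] M. Asaoka, *On invariant volumes of codimension-one Anosov flows and the Verjovsky conjecture*, Invent. Math. 174 (2008); erratum, 178 (2009).

[Av] A. Avila, *On the regularization of conservative maps*, Acta Math. 205 (2010).

[BB] A. Baraviera, C. Bonatti, *Removing zero Lyapunov exponents*, Ergodic Theory Dynam. Systems 23 (2003).

[BFFP] T. Barthelmé, S. Fenley, S. Frankel, R. Potrie, *Dynamical incoherence for a large class of partially hyperbolic diffeomorphisms*, Ergodic Theory Dynam. Systems 41 (2021); arXiv:2002.10315.

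[BFP] T. Barthelmé, S. Fenley, R. Potrie, *Collapsed Anosov flows and self orbit equivalences*, Comment. Math. Helv. 98 (2023); arXiv:2008.06547.

[BGHP] C. Bonatti, A. Gogolev, A. Hammerlindl, R. Potrie, *Anomalous partially hyperbolic diffeomorphisms III: abundance and incoherence*, Geom. Topol. 24 (2020); arXiv:1706.04962.

[BGP] C. Bonatti, A. Gogolev, R. Potrie, *Anomalous partially hyperbolic diffeomorphisms II: stably ergodic examples*, Invent. Math. 206 (2016); arXiv:1506.07804.

[BI] D. Burago, S. Ivanov, *Partially hyperbolic diffeomorphisms of 3-manifolds with abelian fundamental groups*, J. Mod. Dyn. 2 (2008).

[BM] J. Bowden, T. Massoni, *Topological invariance of Liouville structures for taut foliations and Anosov flows*, with an appendix by T. Barthelmé, S. Fenley and R. Potrie, arXiv:2510.15325.

[BPP] C. Bonatti, K. Parwani, R. Potrie, *Anomalous partially hyperbolic diffeomorphisms I: dynamically coherent examples*, Ann. Sci. Éc. Norm. Supér. 49 (2016).

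[BW] C. Bonatti, A. Wilkinson, *Transitive partially hyperbolic diffeomorphisms on 3-manifolds*, Topology 44 (2005).

[BZ] C. Bonatti, J. Zhang, *Transverse foliations on the torus $\mathbb T^2$ and partially hyperbolic diffeomorphisms on 3-manifolds*, Comment. Math. Helv. 92 (2017).

[FP] S. Fenley, R. Potrie, *Partially hyperbolic diffeomorphisms, ergodicity, and transverse foliations in dimension 3*, arXiv:2510.15176.

[Gr] M. Gromov, *Three remarks on geodesic dynamics and fundamental group*, Enseign. Math. 46 (2000).

[GS] R. Gu, Y. Shi, *The Teichmüller space of a 3-dimensional Anosov flow*, arXiv:2602.04249.

[HHU] F. Rodriguez Hertz, M. A. Rodriguez Hertz, R. Ures, *Accessibility and stable ergodicity for partially hyperbolic diffeomorphisms with 1D-center bundle*, Invent. Math. 172 (2008).

[HK] S. Hurder, A. Katok, *Differentiability, rigidity and Godbillon–Vey classes for Anosov flows*, Publ. Math. IHÉS 72 (1990).

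[KH] A. Katok, B. Hasselblatt, *Introduction to the Modern Theory of Dynamical Systems*, Cambridge University Press, 1995.

[Mo] J. Moser, *On the volume elements on a manifold*, Trans. Amer. Math. Soc. 120 (1965).

[Sh] M. Shannon, *Hyperbolic models of transitive topologically Anosov flows in dimension three*, Ann. Sci. Éc. Norm. Supér. (4).

[Y] J. Yang, *Entropy along expanding foliations*, Adv. Math. 389 (2021); arXiv:1601.05504.
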